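\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cW}{\mathcal W}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\BBP}{BBP}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Finite Rank Deformations]{On Finite Rank Deformations of Random Regular Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

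\begin{abstract}
We study the largest eigenvalues of finite rank deformations of a random regular graph of fixed degree. In the critical window of the BBP transition they have the same limit as for the deformed GOE, whether or not the perturbation is localized. Above the transition, a localized perturbation produces an outlier that fluctuates on the scale $N^{-s}$, where $s>1/2$ depends on its position, with semistable limit laws of index $1/s$. The fluctuations become Gaussian when the perturbation is spread over many more than $\sqrt N$ vertices. We also find the law of the second eigenvalue of a random regular graph conditioned to contain a given subgraph.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we describe the transition of Baik, Ben Arous and P\'ech\'e (BBP) for random regular graphs of fixed degree. We obtain the fluctuations of the largest eigenvalues below, at and above the threshold.

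Fix $d\ge3$ and put $q=d-1$. Let $X=X_N$ be the adjacency matrix of a graph $G$ chosen uniformly among the simple $d$-regular graphs on $\{1,\dots,N\}$, where $dN$ is even. Its eigenvalues are $d=\nu_0\ge\nu_1\ge\dots\ge\nu_{N-1}$. We write $\one$ for the all-ones vector and $J=\one\one^T$. The empirical spectral distribution converges to the Kesten--McKay law $\mu_d$ on $[-2\sqrt q,2\sqrt q]$. For $z$ outside this interval, define $\zeta=\zeta(z)$ by
\begin{equation}\label{zeta}
z=\zeta^{-1}+q\zeta,\quad |\zeta|<q^{-1/2};\qquad\text{then}\quad g(z):=\int\frac{d\mu_d(x)}{z-x}=\frac{\zeta}{1-\zeta^2}.
\end{equation}

We consider the eigenvalues $\lambda_1\ge\dots\ge\lambda_N$ of $X+A_N$, where
\[
A_N=\sum_{j=1}^r\theta_ju_ju_j^T=U\Theta U^T
\]
is deterministic, $r$ is fixed, the $\theta_j$ are real and non-zero, and the columns $u_j$ of $U$ are orthonormal.

The transition was discovered in \cite{BBP} for sample covariance matrices and established for the deformed GUE in \cite{P}. Bloemendal and Vir\'ag \cite{BV} found the critical laws for the GOE. For a Wigner matrix, an outlier at a fixed distance from the bulk fluctuates on the scale $N^{-1/2}$, with a law that depends on the $u_j$. It is not universal if they are localized \cite{CDF,PRS}. Renfrew and Soshnikov \cite{RS}, extending \cite{CDF}, proved under fourth moment assumptions that it is Gaussian as soon as $\|u_j\|_\infty\to0$. Knowles and Yin \cite{KY} treated general eigenvectors under stronger tail assumptions.

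For regular graphs of fixed degree, Friedman \cite{F} proved that $\nu_1\to2\sqrt q$. Huang and Yau \cite{HY} proved a local law up to the edge, and Huang, McKenzie and Yau \cite{HMY} proved optimal rigidity and the Tracy--Widom limit. The edge eigenvectors are Gaussian waves \cite{BSz,HHY}. Dense subgraphs, called tangles, are known to create outliers, and their positions are studied in \cite{F,FK,DM}. We know of no earlier result on the fluctuations of outliers, or on the critical window, for these graphs.

Put $\theta_c=1/g(2\sqrt q)=(q-1)/\sqrt q$. For $\theta>\theta_c$, let $\rho_\theta>2\sqrt q$ solve $\theta g(\rho_\theta)=1$. Explicitly,
\begin{equation}\label{rho}
\zeta=\tfrac12\big(\sqrt{\theta^2+4}-\theta\big)=:q^{-s},\qquad \rho_\theta=\theta+d\zeta=q^s+q^{1-s},\qquad s>\tfrac12 .
\end{equation}
The positions of the outliers follow the usual rule (compare \cite{BN}).

\begin{theorem}\label{thm:loc}
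Let the $\theta_j$ be fixed and let $\langle u_j,\one\rangle=o(\sqrt N)$ for all $j$. Suppose that $r_+$ of the $\theta_j$ exceed $\theta_c$. Then $\lambda_1,\dots,\lambda_{r_++1}$ converge in probability to the numbers $d$ and $\rho_{\theta_j}$, $\theta_j>\theta_c$, arranged in decreasing order, and $\lambda_{r_++2}\to2\sqrt q$ in probability.
\end{theorem}

To describe the fluctuations, keep the $\theta_j$ fixed and let $\theta>\theta_c$ be one of them, of multiplicity $k_\theta$. Assume that $\rho_\theta\ne d$, that is, $s\ne1$. The corresponding outliers are $\lambda_{k_0+1},\dots,\lambda_{k_0+k_\theta}$, where $k_0=\#\{j:\theta_j>\theta\}+1_{\{\rho_\theta<d\}}$. Let $U_\theta$ consist of the columns of $U$ that belong to $\theta$, and put
\[
c_\theta=\frac{g(\rho_\theta)}{|g'(\rho_\theta)|}=\frac{(1-\zeta^2)(1-q\zeta^2)}{\zeta(1+\zeta^2)}.
\]
We distinguish two cases.

\smallskip
{\bf Case A} (at most order $\sqrt N$ vertices). All $u_j$ are supported on $\{1,\dots,K\}$, where $K=K_N\le C_0\sqrt N$, and $\|u_j\|_\infty\le C_0K^{-1/2}$ for a constant $C_0$.

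\smallskip
{\bf Case B} (many more than $\sqrt N$ vertices). For all $j$ we have $\|u_j\|_\infty=o(N^{-1/4})$ and $\langle u_j,\one\rangle=o(N^{1/4})$.

\smallskip
Let $d_k=dq^{k-1}$. Let $\Pi^1,\Pi^2,\dots$ be independent symmetric matrices with independent entries on and above the diagonal. For $i<j$, the entry $\Pi^k_{ij}$ is Poisson with mean $d_k/N$, and $\frac12\Pi^k_{ii}$ is Poisson with mean $d_k/(2N)$. Set
\begin{equation}\label{Z}
Z_N=\frac{d\zeta}{(1-q\zeta)N}J+\sum_{k\ge1}\zeta^k\Big(\Pi^k-\frac{d_k}NJ\Big).
\end{equation}
The series converges in $L^2$ because $q\zeta^2<1$. Here $N$ may be any positive number, and the size of the matrix is determined by the context. We write $\xi_N\simeq\xi_N'$ if both sequences are tight and the bounded Lipschitz distance between their laws tends to zero.

\begin{theorem}\label{thm:A}
In Case A put $a_N=K^{2s-1}N^{-s}$. Then
\[
\big(a_N^{-1}(\lambda_{k_0+i}-\rho_\theta)\big)_{i\le k_\theta}\simeq\text{the ordered eigenvalues of }\ c_\theta\,a_N^{-1}U_\theta^TZ_NU_\theta .
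\]
If $k_\theta=1$, no subsequential limit is constant or Gaussian.
\end{theorem}

\begin{remark}\label{rem:semi}
For fixed $K$ the scale is $N^{-s}$. Along a sequence $N=\gamma_Nq^n$ with $n$ an integer and $\gamma_N\to\gamma\in[1,q]$, the substitution $k=n+j$ in \eqref{Z} gives
\[
N^s(Z_N)_{12}\Rightarrow\sum_{j\in\mathbb Z}(\gamma q^{-j})^s\big(P_j-1_{\{s<1\}}\E P_j\big),
\]
where the $P_j$ are independent Poisson variables with means $dq^{j-1}/\gamma$. The diagonal entries are analogous. A sum of $q$ independent copies of this variable is distributed as $q^s$ times one copy, so the law is semistable of index $1/s\in(0,2)$. It depends periodically on $\log_qN$, so one cannot pass to the limit along the full sequence. For example, joining the vertices $1$ and $2$ of a random cubic graph by an extra edge gives $\lambda_2\to(3\sqrt5-1)/2$. The fluctuations have order $N^{-s}$ with $s=\log_2\frac{1+\sqrt5}2\approx0.694$.
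\end{remark}

\begin{theorem}\label{thm:B}
In Case B, the vector $\big(c_\theta^{-1}\sqrt N(\lambda_{k_0+i}-\rho_\theta)\big)_{i\le k_\theta}$ converges in distribution to the ordered eigenvalues of a $k_\theta\times k_\theta$ GOE matrix with off-diagonal variance $d\zeta^2/(1-q\zeta^2)$.
\end{theorem}

Theorem \ref{thm:A} with $K\asymp\sqrt N$ shows that the condition on $\|u_j\|_\infty$ is sharp. In particular, the Wigner criterion $\|u_j\|_\infty\to0$ of \cite{RS} is not sufficient here.

At the threshold, the dependence on the eigenvectors disappears. Let $H$ be an $N\times N$ GOE matrix with off-diagonal variance $1/N$, and let $\omega=(\omega_1,\dots,\omega_p)$ be real. By \cite[Theorem 1.2]{BV}, the largest eigenvalues of
\[
N^{2/3}\Big(H+\sum_{j\le p}(1+\omega_jN^{-1/3})e_je_j^T-2\Big)
\]
converge in finite-dimensional distributions. We call the limit $\BBP(\omega)$. It is minus the spectrum of the multivariate stochastic Airy operator with boundary parameters $-\omega_j$. For the empty list it is the Airy$_1$ point process. Put $\cA=dq/(q-1)^2$.

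\begin{theorem}\label{thm:crit}
Let the $u_j$ be any orthonormal vectors with $\langle u_j,\one\rangle=o(N^{1/3})$. Let the $\theta_j$ depend on $N$ in such a way that
\[
\frac{\sqrt q}{d}(\cA N)^{1/3}(\theta_j-\theta_c)\to\omega_j\in[-\infty,+\infty].
\]
Let $r_+$ be the number of $\omega_j$ equal to $+\infty$, and let $\omega$ list the finite ones. Then, in finite-dimensional distributions,
\[
\Big((\cA N)^{2/3}\big(\lambda_{1+r_++i}/\sqrt q-2\big)\Big)_{i\ge1}\Rightarrow\BBP(\omega).
\]
\end{theorem}

The transition also occurs within the class of regular graphs. Let $\Gamma$ be a fixed connected simple graph on $\{1,\dots,n\}$, with degrees at most $d$ and not all equal to $d$. We assume that $dn$ is even; Remark \ref{rem:parity} shows that this is no restriction. With $X_\Gamma$ and $D_\Gamma$ its adjacency and degree matrices, put
\[
H_\Gamma(z)=z-X_\Gamma-\zeta(z)(d-D_\Gamma),\qquad z\ge2\sqrt q,
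\]
and let $h_\Gamma(z)$ be the smallest eigenvalue of this matrix. By the Perron--Frobenius theorem it is simple and has a positive unit eigenvector $\xi$. The function $h_\Gamma$ is strictly increasing. Also $h_\Gamma(d)>0$, since $H_\Gamma(d)=(D_\Gamma-X_\Gamma)+(1-1/q)(d-D_\Gamma)$.

\begin{theorem}\label{thm:tangle}
Let $\lambda_1\ge\lambda_2\ge\cdots$ be the eigenvalues of $G$ conditioned to contain all edges of $\Gamma$.
\begin{enumerate}
\item[(a)] If $h_\Gamma(2\sqrt q)>0$, then $\big((\cA N)^{2/3}(\lambda_{1+i}/\sqrt q-2)\big)_{i\ge1}$ converges to the Airy$_1$ point process.
\item[(b)] If $h_\Gamma(2\sqrt q)=0$, the same sequence converges to $\BBP(0)$.
\item[(c)] If $h_\Gamma(2\sqrt q)<0$, let $\rho\in(2\sqrt q,d)$ be the zero of $h_\Gamma$, and write $\zeta=\zeta(\rho)=q^{-s}$. Let $b$ be the vector in which the entry $\xi_i$ of $\xi=\xi(\rho)$ is repeated $d-\deg_\Gamma(i)$ times. Then, with $\hat N=Nd^2/q^2$,
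\[
N^s(\lambda_2-\rho)\simeq\frac{\zeta(1-\zeta^2)(1-q\zeta^2)}{1-q\zeta^2+\zeta^2\|b\|^2}\,N^s\langle b,Z_{\hat N}b\rangle .
\]
\end{enumerate}
\end{theorem}

By the Ihara--Bass formula, the three cases correspond to the non-backtracking spectral radius of $\Gamma$ being less than, equal to, or greater than $\sqrt q$. Case (b) is the borderline case in Friedman's theory of tangles. For instance, let $\Gamma$ be the complete graph on four vertices. For $d\ge6$ the second eigenvalue has Tracy--Widom fluctuations, and for $d=5$ it follows the critical BBP law. For $d=4$ it converges to $7/2$ with semistable fluctuations of order $N^{-\log_32}$.

We treat only the upper end of the spectrum. Theorems \ref{thm:A} and \ref{thm:B} do not cover eigenvectors that mix several scales, the value $\rho_\theta=d$, or outliers that approach the edge more slowly than $N^{-2/3}$.

As in \cite{RS}, the proofs start by passing to bilinear forms of the resolvent $R(z)=(z-X)^{-1}$. Let $n_+$ and $n_-$ count positive and negative eigenvalues. Computing the inertia of $\left(\begin{smallmatrix}X-x&U\\U^T&-\Theta^{-1}\end{smallmatrix}\right)$ from each of its two Schur complements gives, for real $x$ outside the spectrum of $X$,
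\begin{equation}\label{inertia}
\#\{i:\lambda_i>x\}=\#\{k:\nu_k>x\}+n_+\big(U^TR(x)U-\Theta^{-1}\big)-\#\{j:\theta_j<0\}.
\end{equation}

The second step is to bound the entries of $R$ at their exact order, since a loss of $N^\epsilon$ would hide every limit law above. We do this by switching a single pair of edges. Switchings entered the resolvent method in \cite{BKY}, and a single switching is also the starting point of \cite{HHW} in the bulk. For the trace of $R$, our edge estimate is a weak form of the loop equations of \cite{HMY,BH}.

The last step identifies the limits of the bilinear forms. Outside the spectrum we prove the following.

\begin{theorem}\label{thm:forms}
Fix $z=q^s+q^{1-s}$ with $s>1/2$, $s\neq1$, and let $\Xi=U^T(R(z)/g(z)-I)U$. In Case A, $\Xi/a_N\simeq U^TZ_NU/a_N$. In Case B, $\sqrt N\,\Xi$ converges in distribution to an $r\times r$ GOE matrix with off-diagonal variance $d\zeta^2/(1-q\zeta^2)$.
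\end{theorem}

Case A rests on a Poisson approximation for non-backtracking walks of logarithmic length. Related approximations appear in \cite{DJPP} for cycles and in \cite{HHM} for distances. A similar mechanism produces stable laws for the Epstein zeta function of a random lattice \cite{So}. At the edge, the limit is a matrix version of the Airy--Green function of \cite{BGS}; see also \cite{BWZ}.

Section 2 contains the resolvent estimates. Theorem \ref{thm:forms} is proved in Section 3, and its counterpart at the edge in Section 4. Section 5 deduces Theorems \ref{thm:loc}--\ref{thm:tangle}. Two combinatorial lemmas are proved in Section 6.

\section{Estimates on the entries of the resolvent}

Put $z_w=\sqrt q\,(2+w(\cA N)^{-2/3})$ and $\tau=\cA^{2/3}q^{-1/2}N^{-1/3}$. By \eqref{zeta}, for fixed $w$ with $\Im w>0$,
\begin{equation}\label{gedge}
g(z_w)=\theta_c^{-1}-\tau\sqrt w+O(\tau^2).
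\end{equation}
We use two kinds of spectral parameters:
\begin{enumerate}
\item[(I)] $|\zeta(z)|=q^{-t}$, with $t\in(1/2,2/3)$ fixed;
\item[(II)] $z=z_{i\eta}$, with $\eta\ge1$ fixed.
\end{enumerate}

Fix a small $\mathfrak c\in(0,1/4)$ and let $\ell_N=\lfloor\frac{\mathfrak c}4\log_qN\rfloor$. A vertex is \emph{good} if its ball of radius $\ell_N$ is a tree. An edge is good if both its ends are. We need the following consequences of the rigidity theorem \cite[Theorem 1.1]{HMY} and of the local law \cite[Theorem 4.2]{HY}, which is recalled in \cite[Theorem 2.12]{HHY}. There is a set $\Omega$ of graphs, invariant under relabelling, with $\P(\Omega^c)=O(N^{-3/4})$, on which:
\begin{enumerate}
\item[(a)] each $\nu_k$, $k\ge1$, is within $N^{-1/2}$ of the upper $\frac{k-1/2}{N-1}$-quantile of $\mu_d$;
\item[(b)] at most $N^{1/4}$ vertices are not good;
\item[(c)] for $z$ of kind (II), $\max_{x,y}|R_{xy}|\le C$, and $R_{xy}=g\zeta^{\dist(x,y)}+o(1)$ uniformly in good $x$ and all $y$.
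\end{enumerate}
We write $\E_\Omega F=\E[F1_\Omega]$.

Let $X^{(k)}_{xy}$ be the number of non-backtracking walks of length $k$ from $x$ to $y$. It is classical that $X^{(k)}=p_k(X)$, where
\[
p_k(2\sqrt q\,x)=q^{k/2}\big(\mathsf U_k(x)-q^{-1}\mathsf U_{k-2}(x)\big),\qquad p_k(d)=\int p_k^2\,d\mu_d=d_k,
\]
the $\mathsf U_k$ are the Chebyshev polynomials of the second kind, and $g\sum_{k\ge0}\zeta^kp_k(x)=(z-x)^{-1}$. Put $Y_k=X^{(k)}-d_kJ/N$, so that $Y_k\one=0$. On $\Omega$ we have
\begin{equation}\label{Ybounds}
\|Y_k\|\le Ckq^{k/2}e^{2kN^{-1/4}}\quad(k\ge1),\qquad \|Y_k\|_\HS^2\le CNq^k\quad(k\le N^{1/8}).
\end{equation}
The first bound follows from (a). For the second, Markov's inequality for polynomials gives $|(p_k^2)'|\le Ck^4q^k$ within distance $N^{-1/2}$ of the support of $\mu_d$. Hence (a) yields $N^{-1}\sum_{i\ge1}p_k(\nu_i)^2\le d_k+Ck^4q^kN^{-1/2}$.

Treating the vector $\one$ separately, we get on $\Omega$, for fixed $\zeta\ne1/q$ and large $N$,
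\begin{equation}\label{series}
\frac{R(z)}{g(z)}=I+\frac{d\zeta}{(1-q\zeta)N}J+\sum_{k\ge1}\zeta^kY_k .
\end{equation}
Splitting this sum at $k=\ell_N$ shows that (c) also holds, uniformly, for $z$ of kind (I).

Let $e=(x,y)$ and $f=(x',y')$ be independent uniform directed edges of $G$. We write $\av$ for the average over $e$ and $f$ with $G$ fixed. Let $R_e$, $R_f$ and $R_{ef}$ be the corresponding $2\times2$ blocks of $R$, and put $\chi=\|R_{ef}\|$. On the infinite tree, $R_e$ would be
\[
R^0=R^0(z)=g(I+\zeta\sigma),\qquad \sigma=\begin{pmatrix}0&1\\1&0\end{pmatrix}.
\]

\begin{proposition}\label{prop:out}
Fix $t\in(1/2,2/3)$ and let $\beta_k=(q^k/N)^{1/2}+(q^k/N)^t$. For large $N$, all $k\ge1$ and all deterministic unit vectors $u,v$,
\[
\E_\Omega|\langle u,Y_kv\rangle|\le C\beta_k,\qquad \E_\Omega\big(\|(Y_k)_e-1_{\{k=1\}}\sigma\|+\|(Y_k)_{ef}\|\big)\le C\beta_k .
\]
\end{proposition}

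\begin{proposition}\label{prop:edge}
There are constants $C,\eta_0$ such that for $\eta\ge\eta_0$ and $z=z_{i\eta}$,
\[
\limsup_{N\to\infty}\tau^{-1}\E_\Omega\big(\|R_e-R^0\|+\chi+|\langle u,(R-g)v\rangle|\big)\le C\eta^{-1/4}
\]
for all deterministic unit vectors $u,v$ with $\langle u,\one\rangle,\langle v,\one\rangle=o(N^{1/3})$.
\end{proposition}

The next lemma, proved in the appendix, reduces bilinear forms to entries.

\begin{lemma}\label{lem:perm}
Let $Y$ be a complex symmetric matrix with $Y\one=0$, let $\pi$ be a uniform permutation, and let $u,v$ be real unit vectors. Then
\[
\E\Big|\sum_{i,j}u_iv_jY_{\pi(i)\pi(j)}\Big|\le\frac CN\Big(\|Y\|_\HS+\sum_x|Y_{xx}|\Big).
\]
\end{lemma}

On $\Omega$, define the \emph{defect} of a good edge $e=(x,y)$ by
\[
\varepsilon_e=1+(R_e^{-1})_{12}=1-R_{xy}/\det R_e ,
\]
and put $\varepsilon_e=0$ for the other edges. Since $\det R^0=g\zeta$, property (c) gives $\varepsilon_e=o(1)$ uniformly.

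If $x,y,x',y'$ are distinct and span only the edges $e$ and $f$, we \emph{switch} by replacing these edges with $\tilde e=(x,y')$ and $\tilde f=(x',y)$. Otherwise we do nothing. This is an involution on the triples $(G,e,f)$, so it preserves their uniform law. Quantities computed for the new triple carry a tilde. Let $\cE$ be the event that, both before and after the switching, the graph lies in $\Omega$ and the two edges are good and at distance at least $\ell_N$. Then $\cE$ is invariant under the involution, and $\P(\cE^c)=O(N^{-3/4})$.

\begin{lemma}\label{lem:switch}
For $z$ of either kind, on $\cE$,
\begin{equation}\label{switch}
\tilde\varepsilon_{\tilde e}=-(R_e^{-1}R_{ef}R_f^{-1})_{12}+O(\chi^2+\tilde\chi^2).
\end{equation}
Consequently, $\E_\Omega|\varepsilon_e|^p\le C\E_\Omega\chi^p+CN^{-3/4}$ for $p=1,2$.
\end{lemma}

\begin{proof}
Let $V=\{x,y,x',y'\}$. By (c), the blocks $R_V$ and $\tilde R_V$ are within $o(1)$ of invertible block diagonal matrices. Since $X-\tilde X$ is supported on $V$, the resolvent identity gives
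\[
R_V^{-1}+X_V=\tilde R_V^{-1}+\tilde X_V .
\]
Compare the $(x,y')$ entries. On the left, $X_{xy'}=0$, and expanding in $R_{ef}$ gives $-(R_e^{-1}R_{ef}R_f^{-1})_{12}+O(\chi^2)$. On the right, $\tilde X_{xy'}=1$, and the same expansion gives $\tilde\varepsilon_{\tilde e}+O(\tilde\chi^2)$. This proves \eqref{switch}. The moment bound follows because the involution preserves the law and $\cE$.
\end{proof}

The defects determine the entries of $R$ along edges. For a good edge, $R_{xy}=(1-\varepsilon_e)(R_{xx}R_{yy}-R_{xy}^2)$. At the tree values, the derivative of this equation in $R_{xy}$ is $1+2g\zeta=(1+\zeta^2)/(1-\zeta^2)\ne0$. By the implicit function theorem,
\begin{equation}\label{BP}
R_{xy}=\phi(R_{xx}R_{yy},\varepsilon_e),\qquad\text{while}\qquad zR_{xx}-\sum_{y\sim x}R_{xy}=1 .
\end{equation}
Here $\phi$ is analytic near $(g^2,0)$, with $\phi(g^2,0)=g\zeta$ and $g\,\partial_1\phi(g^2,0)=\kappa:=\zeta/(1+\zeta^2)$. The second equation is the diagonal of $(z-X)R=I$.

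\begin{proof}[Proof of Proposition \ref{prop:out}]
Let $z$ be of kind (I). Every row of $Y_k$ has $\ell^1$ norm at most $2d_k$. By \eqref{Ybounds} and \eqref{series}, on $\Omega$,
\[
\av\chi\le\frac C{N^2}\sum_{x,y}|R_{xy}|\le\frac CN+C\sum_{k\ge1}q^{-tk}\min\Big\{\frac{q^k}N,\Big(\frac{q^k}N\Big)^{1/2}\Big\}\le CN^{-t}.
\]
(The terms with $k>N^{1/8}$ were absorbed in $C/N$.) Lemma \ref{lem:switch} now gives $\E_\Omega|\varepsilon_e|\le CN^{-t}$.

Put $\delta_x=R_{xx}-g$. On good edges,
\begin{equation}\label{lin}
R_{xy}=g\zeta+\kappa(\delta_x+\delta_y)+O(|\varepsilon_e|)+o(|\delta_x|+|\delta_y|).
\end{equation}
Insert this in the second equation of \eqref{BP}, and use $zg-dg\zeta=1$ and $z-d\kappa=\kappa(\zeta^{-2}+q\zeta^2)$. The $O(N^{1/4})$ vertices incident to an edge that is not good contribute $O(1)$ each, so
\[
\big\|(\zeta^{-2}+q\zeta^2-X)\delta\big\|_1\le CN\av|\varepsilon_e|+o(1)\|\delta\|_1+CN^{1/4}.
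\]
The matrix on the left has inverse $\frac{\zeta^2}{1-\zeta^4}\sum_{k\ge0}\zeta^{2k}X^{(k)}$, which is bounded on $\ell^1$ because $q|\zeta|^2<1$. Together with \eqref{lin}, this gives $\E_\Omega\|R_e-R^0\|\le CN^{-t}$, uniformly on the circle $|\zeta|=q^{-t}$.

Cauchy's formula for the coefficients in \eqref{series} now yields
\[
\E_\Omega\|(Y_k)_e-1_{\{k=1\}}\sigma\|\le C(q^k/N)^t .
\]
In particular, this bounds $\E_\Omega N^{-1}\sum_x|(Y_k)_{xx}|$. By \eqref{Ybounds}, $N^{-1}\|Y_k\|_\HS\le C\beta_k$ for all $k$, which bounds $(Y_k)_{ef}$. Since the law of $G$ on $\Omega$ is invariant under relabelling, Lemma \ref{lem:perm} gives the bound on $\langle u,Y_kv\rangle$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:edge}]
In this proof the constants do not depend on $\eta$, and $N$ is large depending on $\eta$. We work on $\Omega$ and put
\[
m=\frac1N\Tr R,\qquad \delta_x=R_{xx}-m,\qquad \Lambda=\frac{|m-g|}\tau,\qquad \cD=\av\big(|\delta_x|^2+|\varepsilon_e|^2\big).
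\]
By (b) and (c), $m=g+o(1)$. Since $N\Im z\asymp\eta/\tau$, the Ward identity and \eqref{gedge} give
\begin{equation}\label{Phi}
\av\chi^2\le4\Phi,\qquad \Phi:=\frac{\|R\|_\HS^2}{N^2}=\frac{|\Im m|}{N\Im z}\le\frac{C\tau^2}\eta(\Lambda+\sqrt\eta).
\end{equation}

\emph{Step 1: an equation for $m$.} Let $\phi_2(m)=\partial_2\phi(m^2,0)$. On good edges,
\begin{equation}\label{quad}
R_{xy}=\phi(m^2,0)+\kappa'(\delta_x+\delta_y)+\phi_2(m)\varepsilon_e+O(|\delta_x|^2+|\delta_y|^2+|\varepsilon_e|^2),
\end{equation}
where $\kappa'=\sqrt q/d+o(1)$ does not depend on the edge. Put $P(m)=zm-d\phi(m^2,0)-1$. By \eqref{BP}, at all but $O(N^{1/4})$ vertices $x$,
\[
P(m)+\big((z-d\kappa'-\kappa'X)\delta\big)_x=\phi_2(m)\sum_{y\sim x}\varepsilon_{(x,y)}+O\Big(\sum_{y\sim x}\big(|\delta_x|^2+|\delta_y|^2+|\varepsilon_{(x,y)}|^2\big)\Big).
\]
At the remaining vertices the error is $O(1)$. The matrix acting on $\delta$ is $\frac{\sqrt q}d(d-X)+o(1)$, which has a bounded inverse on $\one^\perp$ by (a). Moreover $\delta\perp\one$. Projecting onto $\one^\perp$ therefore gives $\cD\le C\av|\varepsilon_e|^2+CN^{-3/4}$. By Lemma \ref{lem:switch},
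\begin{equation}\label{D}
\E_\Omega\cD\le C\E_\Omega\Phi+CN^{-3/4}.
\end{equation}
Averaging over $x$ instead gives
\begin{equation}\label{Peq}
P(m)=d\phi_2(m)\av\varepsilon_e+O(\cD+N^{-3/4}).
\end{equation}

\emph{Step 2: the function $P$.} It vanishes at $g$. It also vanishes at the value $g^*$ obtained from the other root $1/(q\zeta)$ of $z=\zeta^{-1}+q\zeta$, namely $g^*=\theta_c^{-1}+\tau\sqrt{i\eta}+O(\tau^2)$. Since $\phi(m^2,0)=\frac12(\sqrt{1+4m^2}-1)$, we have $P''(m)=-2d(1+4m^2)^{-3/2}\ne0$. Now $\Im m\le0$ while $\Im g^*\asymp\tau\sqrt\eta$, so $|m-g^*|\asymp\tau(\Lambda+\sqrt\eta)$. Thus, on a small lower half-disc centred at $\theta_c^{-1}$,
\[
|P(m)|\asymp\tau^2\Lambda(\Lambda+\sqrt\eta),\qquad |P'(m)|\le C\tau(\Lambda+\sqrt\eta).
\]
It follows that
\[
F(m)=\frac{\phi_2(m)\overline{P(m)}}{|P(m)|+\tau^2}
\]
is bounded on this half-disc and has Lipschitz constant at most $C\sqrt\eta/\tau$ there. We use $|P|\le\tau^2+|P|^2/(|P|+\tau^2)$ and $N^{-3/4}=o(\tau^2)$. Then \eqref{D} and \eqref{Peq} give
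\begin{equation}\label{Pbound}
\E_\Omega|P(m)|\le C\tau^2+C\E_\Omega\Phi+d\,\big|\E_\Omega F(m)\varepsilon_e\big|.
\end{equation}

\emph{Step 3: the average defect.} Applying the involution and then \eqref{switch}, we get
\[
\E_\Omega F(m)\varepsilon_e=-\E\big[1_\cE F(\tilde m)(R_e^{-1}R_{ef}R_f^{-1})_{12}\big]+O(\E_\Omega\Phi+N^{-3/4}).
\]
We make three replacements on the right.

First, we replace $F(\tilde m)$ by $F(m)$. With $D=X-\tilde X$ we have $\tilde R-R=-R(D-D\tilde RD)R$. The middle factor is bounded and supported on $V$, so
\[
|\tilde m-m|\le\frac{C}{N\Im z}\sum_{v\in V}|\Im R_{vv}|\le C\Phi+\frac{C\tau}\eta\sum_{v\in V}|\delta_v| .
\]
By the Cauchy--Schwarz inequality, this replacement costs at most
\[
C\sqrt\eta\,\tau^{-1}\E_\Omega\Phi^{3/2}+C\E_\Omega(\cD\Phi)^{1/2}.
\]
Second, we replace $R_e$ and $R_f$ by $mI+\phi(m^2,0)\sigma$. By \eqref{quad} this costs $C\E_\Omega(\cD\Phi)^{1/2}$. Third, we replace $1_\cE$ by $1_\Omega$, at a cost of $CN^{-3/4}$.

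Now only $R_{ef}$ depends on $e$ and $f$. Every entry of $\av R_{ef}$ equals $N^{-2}\langle\one,R\one\rangle=1/(N(z-d))$, so the remaining term is $O(1/N)$.

Combining these bounds with \eqref{Phi}, \eqref{D} and \eqref{Pbound}, we obtain
\[
\E_\Omega\Lambda(\Lambda+\sqrt\eta)\le C+\frac C\eta\E_\Omega(\Lambda+\sqrt\eta)^{3/2}\le C'+\frac{C'}\eta\E_\Omega\Lambda^2 .
\]
For $\eta\ge\eta_0:=2C'$ this gives $\E_\Omega\Lambda\le C\eta^{-1/2}$. Hence $\E_\Omega(\Phi+\cD)\le C\tau^2\eta^{-1/2}+CN^{-3/4}$. The bounds on $R_e$ and $\chi$ follow from \eqref{quad} and \eqref{Phi}.

For the bilinear form, apply Lemma \ref{lem:perm} to $Y=R-g-(\frac1{z-d}-g)J/N$. This matrix satisfies $N^{-1}\|Y\|_\HS\le\Phi^{1/2}+CN^{-1/2}$. The term containing $J$ contributes $o(\tau)$ by the assumption on $u$ and $v$.
\end{proof}

\section{Fluctuations of bilinear forms outside the spectrum}

For $K\le C_0\sqrt N$, let $h_0\ge0$ be the least integer with $Kq^{h_0}\ge\sqrt N$, so that $q^{2h_0}\asymp N/K^2$.

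When $K$ is fixed and even, we also consider the list $V$ of the ends of $K/2$ independent uniform directed edges. We then write $\sigma$ and $R^0$ for the block diagonal $K\times K$ matrices built from the $2\times2$ matrices of Section 2. Let $\hat\Pi^k$ be defined as $\Pi^k$ with $\hat N=Nd^2/q^2$ in place of $N$, and let $\hat\Pi^k=0$ for $k\le0$. The following lemma is proved in the appendix.

\begin{lemma}\label{lem:poisson}
Fix $L\ge1$ and let $h=h_0+L$. For each of the following statements there is a coupling under which it holds for all $1\le k\le2h$ simultaneously, with probability $1-o(1)$:
\begin{enumerate}
\item[(i)] $X^{(k)}_{ij}=\Pi^k_{ij}$ for all $i,j\le K$;
\item[(ii)] $X^{(k)}_V=1_{\{k=1\}}\sigma+\hat\Pi^k+\sigma\hat\Pi^{k-1}+\hat\Pi^{k-1}\sigma+\sigma\hat\Pi^{k-2}\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:forms} in Case A]
Choose $t<s$ in Proposition \ref{prop:out}, and note that $a_N\asymp\zeta^{2h_0}/K$. On $\Omega$, the terms with $k>2h$ in \eqref{series} contribute to $\Xi$ a matrix of expected norm at most
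\[
C\sum_{k>2h}\zeta^k\beta_k\le C\zeta^{2h_0}(K^{-1}+K^{-2t})q^{-2L(s-t)}\le Ca_Nq^{-2L(s-t)} .
\]
The same bound holds for these terms in $U^TZ_NU$, since the entries of $U^T\Pi^kU$ have variance $O(q^k/N)$. By Lemma \ref{lem:poisson}(i), the remaining parts of $\Xi$ and $U^TZ_NU$ coincide with probability $1-o(1)$. Letting $N\to\infty$ and then $L\to\infty$ shows that the distance between the two normalized laws tends to zero.

For tightness, write the remaining part as
\[
\sum_{k\le2h}\zeta^kU^T\Pi^kU+\frac{d\zeta(q\zeta)^{2h}}{(1-q\zeta)N}U^TJU .
\]
For fixed $L$ the second term is $O(a_N)$, because $\|U^TJU\|\le rK$. In the first term, a Poisson point with index $k$ contributes $O(a_N\zeta^{k-2h_0})$. The expected number of points with $k\le2h_0+j$ is $O(q^j)$ for every integer $j$. So this term is also tight on the scale $a_N$.
\end{proof}

The same argument applies to $R_V$ when $1/2<s<1$. We use Lemma \ref{lem:poisson}(ii) and the second bound of Proposition \ref{prop:out}. For $k\ge3$ the means agree exactly, because $(q/d)^2(d_k+2d_{k-1}+d_{k-2})=d_k$. The other deterministic terms are $O(1/N)=o(N^{-s})$. We obtain
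\begin{equation}\label{RV}
N^s(R_V-R^0)\simeq N^sg\,(I+\zeta\sigma)Z_{\hat N}(I+\zeta\sigma).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:forms} in Case B]
Again take $t<s$. On $\Omega$, the terms with $k>L$ contribute at most $C(\zeta\sqrt q)^L+CN^{1/2-t}$ to $\sqrt N\,\Xi$ in expectation. In the other terms, the multiples of $J$ contribute $o(1)$. So do the diagonal entries of the $X^{(k)}$, which vanish at good vertices.

It remains to treat the matrix $Y$ obtained from $\sum_{k=1}^L\zeta^kX^{(k)}$ by removing the diagonal. Its entries are bounded, and each row has a bounded number of non-zero entries. Also $N^{-1}\|Y\|^2_\HS\to\varsigma_L^2:=\sum_{k=1}^L\zeta^{2k}d_k$ on $\Omega$.

Fix a graph in $\Omega$ and relabel it by a uniform permutation $\pi$. For a symmetric $r\times r$ matrix $T$, put $B=\sqrt N\,UTU^T$ and $F=\sum_{i\ne j}B_{ij}Y_{\pi(i)\pi(j)}$. Sorting the $2n$ indices in $F^n$ by their coincidences gives
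\[
\E F^n=\sum_{\mathcal H}\frac{B(\mathcal H)\,Y(\mathcal H)}{N(N-1)\cdots(N-v+1)}.
\]
Here $\mathcal H$ runs over the loopless multigraphs obtained by gluing the ends of $n$ labelled directed edges, and $v$ is the number of vertices of $\mathcal H$. The quantity $B(\mathcal H)$ is the sum, over injective labellings of the vertices, of the product of the entries of $B$ along the edges. The quantity $Y(\mathcal H)$ is defined in the same way. If $\mathcal H$ has $c$ components, then $Y(\mathcal H)=O(N^c)$ and $c\le v/2$.

By inclusion--exclusion, $B(\mathcal H)$ is a bounded linear combination of terms $N^{n/2}\prod S_j$, with one factor for each vertex of a multigraph obtained from $\mathcal H$ by further gluing. For a vertex of degree $j$, the factor $S_j$ is a sum over $i$ of a product of $j$ entries from row $i$ of $U$. The assumptions give $S_2=O(1)$ and $S_j=o(N^{1/2-j/4})$ for $j\ne2$. Hence $B(\mathcal H)=O(N^{v/2})$, and $B(\mathcal H)=o(N^{v/2})$ unless all degrees equal two.

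Only disjoint unions of double edges therefore survive. For even $n$ there are $(n-1)!!\,2^{n/2}$ of them, and each contributes $(\varsigma_L^2\Tr T^2)^{n/2}+o(1)$. So $F\Rightarrow N(0,2\varsigma_L^2\Tr T^2)$. The Cram\'er--Wold theorem and the limit $\varsigma_L^2\to d\zeta^2/(1-q\zeta^2)$ finish the proof.
\end{proof}

\section{Fluctuations of bilinear forms at the edge}

Consider random $r\times r$ matrix functions given by finite sums
\[
\cW_N(w)=C_N+\sum_{k\ge1}\frac{\xi_{N,k}\xi_{N,k}^T}{w-\alpha_{N,k}},\qquad \alpha_{N,1}\ge\alpha_{N,2}\ge\cdots,\quad \xi_{N,k}\in\R^r,
\]
with $C_N$ real symmetric. We call the sequence \emph{admissible} if the following two conditions hold.
\begin{enumerate}
\item[(i)] $(\alpha_{N,k},\xi_{N,k})_{k\ge1}$ converges in finite-dimensional distributions to $(\alpha_k,\xi_k)_{k\ge1}$, where $(\alpha_k)$ is the Airy$_1$ point process and the $\xi_k$ are independent $N(0,I_r)$ vectors, independent of it.
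\item[(ii)] $\cW_N(i\eta)+\sqrt{i\eta}\,I\to0$ in probability, as first $N\to\infty$ and then $\eta\to\infty$.
\end{enumerate}
The next lemma uses compactness of random Herglotz functions, as in \cite{AW}.

\begin{lemma}\label{lem:herglotz}
There is a random meromorphic function $\cW$, whose joint law with $(\alpha_k)$ depends only on $r$, with the following property. For every admissible sequence and almost all real $x_1,\dots,x_p$,
\[
\big((\alpha_{N,k})_k,\cW_N(x_1),\dots,\cW_N(x_p)\big)\Rightarrow\big((\alpha_k)_k,\cW(x_1),\dots,\cW(x_p)\big).
\]
For each real symmetric matrix $B$ and almost every $x$, the matrix $\cW(x)+B$ is almost surely invertible.
\end{lemma}

\begin{proof}
For $c\in\R^r$, the function $-\langle c,\cW_Nc\rangle$ is a Herglotz function. Herglotz functions that are bounded at one point form a compact family. By (ii), $\cW_N$ is therefore tight for locally uniform convergence in the upper half-plane. Along a subsequence we may assume that $\cW_N$, the $\alpha_{N,k}$ and the $\xi_{N,k}$ converge almost surely. Call the first limit $\cW$.

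Given a bounded real interval, choose $n$ so that $\alpha_n$ is at distance more than $1$ to its left. Subtract the first $n$ pole terms from $\cW_N$. The remainder has the same form as $\cW_N$, converges at $w=i$, and has no poles near the interval. For $w$ near the interval, each of its poles $\alpha$ satisfies
\[
|(w-\alpha)^{-1}-(i-\alpha)^{-1}|\le C\,|\Im(i-\alpha)^{-1}| .
\]
So the remainder is uniformly bounded near the interval, and it converges there by Vitali's theorem. Thus $\cW$ is meromorphic, with poles $\alpha_k$ and residues $\xi_k\xi_k^T$, and $\cW_N\to\cW$ away from the poles. By (ii),
\begin{equation}\label{pin}
\cW(i\eta)+\sqrt{i\eta}\,I\to0\quad\text{in probability as }\eta\to\infty.
\end{equation}

Take two such limits, possibly of different admissible sequences, and couple them so that they share $(\alpha_k,\xi_k)_k$. By the Nevanlinna representation they differ by an affine function of $w$, and \eqref{pin} forces it to vanish. This proves uniqueness of the law. By \eqref{pin} again, $\det(\cW+B)$ is almost surely not identically zero. The last claim follows from Fubini's theorem.
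\end{proof}

Put $\alpha_{N,k}=(\cA N)^{2/3}(\nu_k/\sqrt q-2)$. Let $v_0=\one/\sqrt N$, and let $v_1,v_2,\dots$ complete it to a uniformly chosen orthonormal eigenbasis. We use three known results.
\begin{enumerate}
\item[(d)] $(\alpha_{N,k})_{k\ge1}$ converges to the Airy$_1$ point process \cite[Theorem 1.2]{HMY}.
\item[(e)] For a fixed vertex $o$, the variables $\sqrt Nv_k(o)$, $k\ge1$, converge to independent standard Gaussians \cite[Theorem 1.1]{HHY}.
\item[(f)] With probability $1-o(1)$, the following holds for every $\psi\perp\one$ with $\|\psi\|^2=N$ and $\|X\psi-2\sqrt q\psi\|=o(\sqrt N)$. The empirical law of $(\psi(x),\psi(y))$ over the directed edges is weakly within $o(1)$ of a centred Gaussian law with equal variances in $[0,1]$ \cite[Theorem 2]{BSz}.
\end{enumerate}

\begin{proposition}\label{prop:adm}
Up to a deterministic bound $o(1)$, locally uniform in $w$, the following sequences are admissible:
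\begin{enumerate}
\item[(1)] $\tau^{-1}\big(U^TR(z_w)U-\theta_c^{-1}I\big)$, if $\langle u_j,\one\rangle=o(N^{1/3})$ for all $j$;
\item[(2)] $\big\langle b,(R_V(z_w)-R^0(2\sqrt q))b\big\rangle\big/\big(\tau\langle b,\Sigma b\rangle\big)$, where $V$ is as in Section 3, $b\ne0$ is a fixed vector, and $\Sigma=I+\frac{2\sqrt q}d\sigma$;
\item[(3)] the upper left $r\times r$ block of $N^{1/3}\big((2+wN^{-2/3}-H)^{-1}-I\big)$, where $H$ is the GOE matrix.
\end{enumerate}
\end{proposition}

\begin{proof}
In (1) and (2), the eigenvalue $\nu_0$ contributes $o(1)$. The other terms have the required form, with $\xi_{N,k}=\sqrt NU^Tv_k$ in (1) and $\xi_{N,k}=\sqrt N\langle b,v_k|_V\rangle/\langle b,\Sigma b\rangle^{1/2}$ in (2). Condition (ii) follows from Proposition \ref{prop:edge} and \eqref{gedge}. For (2) we also use $R^0(z)=gI+\frac{zg-1}d\sigma$, which gives $R^0(z_w)-R^0(2\sqrt q)=-\tau\sqrt w\,\Sigma+O(\tau^2)$.

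To prove (i), fix a unit vector $c\in\R^n$ and let $\psi=\sqrt N\sum_{k=1}^nc_kv_k$. Then (f) applies to $\psi$, with a random variance $\varsigma^2\le1$. By (e), $\E e^{-\varsigma^2/2}\to e^{-1/2}$, so $\varsigma\to1$ in probability. No second moment is then lost in the limit, and the limiting correlation is $\lim\langle\psi,X\psi\rangle/(dN)=2\sqrt q/d$. Given the graph, the edges that make up $V$ are independent. So in (2) the conditional law of $\sum_kc_k\xi_{N,k}$ tends to $N(0,1)$ in probability. Together with (d), this gives (i).

For (1), let $\mathbf y_x=(\sqrt Nv_k(x))_{k\le n}$. By the previous paragraph and the Cram\'er--Wold theorem, the empirical law of the $\mathbf y_x$ tends to $N(0,I_n)$ in probability. The second moments agree, so the convergence holds in the quadratic Wasserstein distance.

Take independent $N(0,I_n)$ vectors $\mathbf g_1,\dots,\mathbf g_N$, independent of the graph. Choose $\pi$ uniformly among the permutations that minimize $\sum_i\|\mathbf g_i-\mathbf y_{\pi(i)}\|^2$. Given the graph and its eigenvectors, $\pi$ is uniform and the differences $\Delta_i=\mathbf g_i-\mathbf y_{\pi(i)}$ are exchangeable. Moreover $\E\|\Delta_1\|^2\to0$.

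Since $\sum_x\mathbf y_x=0$, we may replace each $u_j$ by its projection $u_j'$ onto $\one^\perp$. The Gram matrix of these projections tends to $I$. By exchangeability,
\[
\E\Big\|\sum_iu_j'(i)\Delta_i\Big\|^2=\|u_j'\|^2\big(\E\|\Delta_1\|^2-\E\langle\Delta_1,\Delta_2\rangle\big)\to0 .
\]
Relabelling by $\pi$ preserves the joint law of the graph and its eigenvectors. So (i) follows from (d). (Gaussian projections of edge eigenvectors are also the subject of \cite{Na}, which we do not use.)

In (3), condition (i) follows from the GOE edge limit and the Haar distribution of the eigenvectors. Let $m$ be the normalized trace of the resolvent at $z=2+i\eta N^{-2/3}$, and let $g_{sc}$ be the Stieltjes transform of the semicircle law. Then $\E|m-g_{sc}(z)|^2\le C(N\Im z)^{-2}$ by \cite[Theorem 1.1]{BMP}. Given the eigenvalues, the $(i,j)$ entry of the resolvent has mean $m\delta_{ij}$ and variance at most $C|\Im m|/(N\Im z)$. Since $g_{sc}(z)=1-N^{-1/3}\sqrt{i\eta}+O(N^{-2/3})$, condition (ii) follows.
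\end{proof}

\section{Proofs of Theorems \ref{thm:loc}--\ref{thm:tangle}}

\begin{proof}[Proof of Theorem \ref{thm:loc}]
Apply Proposition \ref{prop:out} to \eqref{series}, with $t$ close to $1/2$. This shows that
\begin{equation}\label{lln}
U^TR(z)U-g(z)I\to0
\end{equation}
in probability, locally uniformly in $z\notin[-2\sqrt q,2\sqrt q]\cup\{d\}$. Let $x>2\sqrt q$ differ from $d$ and from the $\rho_{\theta_j}$. By \eqref{inertia}, with probability $1-o(1)$ the number of eigenvalues above $x$ is
\[
1_{\{x<d\}}+\#\{j:\theta_j>\theta_c,\ \rho_{\theta_j}>x\}.
\]
The lower bound on $\lambda_{r_++2}$ follows from interlacing and (a).
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:A} and \ref{thm:B}]
In Case B put $a_N=N^{-1/2}$. By Cauchy's formula, \eqref{lln} may be differentiated. So for fixed $x$, with $g$, $g'$ and $\Xi$ evaluated at $\rho_\theta$,
\[
U^TR(\rho_\theta+a_Nx)U-\Theta^{-1}=(\theta^{-1}I-\Theta^{-1})+a_N\big(g\,\Xi/a_N+g'xI+o_P(1)\big).
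\]
The matrix $\Xi/a_N$ is tight by Theorem \ref{thm:forms}. Let $\Xi_\theta$ be the block of $\Xi$ that belongs to $\theta$. Taking the Schur complement onto this block changes it by $O_P(a_N^2)$. Hence \eqref{inertia} gives
\[
\#\{i:\lambda_i>\rho_\theta+a_Nx\}=k_0+n_+\big(c_\theta\Xi_\theta/a_N-xI+o_P(1)\big).
\]
Let $x$ run over a fine finite grid. We see that $(\lambda_{k_0+i}-\rho_\theta)/a_N$ differs by $o_P(1)$ from the $i$-th eigenvalue of $c_\theta\Xi_\theta/a_N$. The limit laws now follow from Theorem \ref{thm:forms}.

Finally, let $k_\theta=1$ in Case A, and let $u$ be the eigenvector. A positive fraction of its $K$ entries exceed $\frac12K^{-1/2}$ in modulus. The term $k=2h_0+1$ in \eqref{Z} therefore gives the infinitely divisible variable $\langle u,Z_Nu\rangle/a_N$ jumps of order one, with total intensity bounded below. So every subsequential limit has a non-zero L\'evy measure.
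\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:crit}]
Passing to subsequences, we may assume that each $\theta_j$ has a constant sign. Let $\cW_N$ be the function (1) of Proposition \ref{prop:adm}. Then
\[
\tau^{-1}\big(U^TR(z_x)U-\Theta^{-1}\big)=\cW_N(x)+\diag\big(\tau^{-1}(\theta_c^{-1}-\theta_j^{-1})\big).
\]
Note that $\theta_c^2\tau=dq^{-1/2}(\cA N)^{-1/3}$. So the $j$-th entry of the diagonal matrix tends to $\omega_j$ if $\theta_j>0$, and to $+\infty$ if $\theta_j<0$.

Take the Schur complement onto the indices with finite limits, and apply \eqref{inertia} and Lemma \ref{lem:herglotz}. Jointly for almost every finite collection of real $x$,
\begin{equation}\label{count}
\#\{i:\lambda_i>z_x\}-1-r_+\Rightarrow\#\{k:\alpha_k>x\}+n_+\big(\cW(x)+\diag\omega\big),
\end{equation}
where $\cW$ has the size of $\omega$. The same argument, with the function (3), shows that the counting function of the deformed GOE converges to the right side of \eqref{count}. That side is therefore the counting function of $\BBP(\omega)$.
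\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tangle}]
Give the vertex $i$ of $\Gamma$ a set of $d-\deg_\Gamma(i)$ free half-edges. Their total number $K$ is even. Let $S$ be the $K\times n$ incidence matrix between these half-edges and the vertices, so that $S^TS=d-D_\Gamma$.

Let $G'$ be a uniform $d$-regular graph on the other $N-n$ vertices. Choose $K/2$ independent uniform directed edges of $G'$, with list of ends $V$. Delete these edges and attach the vertices of $V$, in order, to the free half-edges.

With probability $1-o(1)$ the chosen edges form an induced matching. On that event, the construction yields exactly the $d$-regular graphs in which $\Gamma$ is induced and its $K$ outside neighbours are distinct and pairwise non-adjacent. Each such graph arises in $\prod_i(d-\deg_\Gamma i)!$ ways. A first moment bound in the pairing model shows that these graphs have conditional probability $1-o(1)$. We may therefore work with the constructed graph.

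Let $X'$, $R'$ and $\nu'_k$ refer to $G'$. Replacing $N$ by $N-n$ in the scalings does not affect the limits. Put
\[
Q=(R'_V)^{-1}+\sigma,\qquad \cM(z)=z-X_\Gamma-S^TQ^{-1}S .
\]
Eliminating the vertices of $G'$ outside $V$ reduces $z-X'$ to $(R'_V)^{-1}$. It reduces $z-X$ to $\left(\begin{smallmatrix}Q&-S\\-S^T&z-X_\Gamma\end{smallmatrix}\right)$. Since $(R^0)^{-1}=\zeta^{-1}I-\sigma$, both $R'_V$ and $Q$ are positive definite when $z$ is real and $R'_V$ is close to $R^0$. In that case
\begin{equation}\label{inertia2}
\#\{i:\lambda_i>z\}=\#\{k:\nu'_k>z\}+n_-(\cM(z)).
\end{equation}
Moreover, for real $z_0\ge2\sqrt q$, $\zeta=\zeta(z_0)$ and small $\Delta=R'_V(z)-R^0(z_0)$, expanding the two inverses gives
\begin{equation}\label{Mexp}
\cM(z)=H_\Gamma(z_0)+(z-z_0)-S^T(I-\zeta\sigma)\Delta(I-\zeta\sigma)S+O(\|\Delta\|^2).
\end{equation}

For (a) and (b), take $z_0=2\sqrt q$ and $z=z_x$. By Proposition \ref{prop:adm}(2), Lemma \ref{lem:herglotz} and polarization, $\Delta=O_P(\tau)$ for almost every $x$. In case (a), $\cM$ is then positive definite with probability $1-o(1)$. The claim follows from \eqref{inertia2} and (d).

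In case (b), all eigenvalues of $\cM$ except the smallest stay bounded below by a positive constant. The smallest equals $-\langle b',\Delta b'\rangle+O_P(\tau^2)$, where $b'=(I-\zeta\sigma)S\xi$. This vector is non-zero because $\xi$ is positive. So
\[
\#\{i:\lambda_i>z_x\}-1\Rightarrow\#\{k:\alpha_k>x\}+1_{\{\cW(x)>0\}},
\]
jointly for almost every finite collection of $x$, with a scalar $\cW$. This is \eqref{count} for $\omega=(0)$.

For (c), take $z=z_0=\rho+xN^{-s}$ and note that $1/2<s<1$. By Proposition \ref{prop:out}, $R'_V-R^0\to0$ in probability, uniformly near $\rho$, and hence so does its derivative. Thus $\Delta=R'_V(\rho)-R^0(\rho)+o_P(N^{-s})$, and this is $O_P(N^{-s})$ by \eqref{RV}.

Let $b=S\xi$. Since $\zeta'(z)=-\zeta^2/(1-q\zeta^2)$, the smallest eigenvalue of $\cM$ is
\[
\Big(1+\frac{\zeta^2\|b\|^2}{1-q\zeta^2}\Big)xN^{-s}-\big\langle b,(I-\zeta\sigma)\Delta(I-\zeta\sigma)b\big\rangle+o_P(N^{-s}).
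\]
By \eqref{inertia2}, with probability $1-o(1)$ we have $\lambda_2>z$ exactly when this number is negative. Finally, by \eqref{RV} and $g(1-\zeta^2)^2=\zeta(1-\zeta^2)$,
\[
N^s\big\langle b,(I-\zeta\sigma)\Delta(I-\zeta\sigma)b\big\rangle\simeq\zeta(1-\zeta^2)N^s\langle b,Z_{\hat N}b\rangle .\qedhere
\]
\end{proof}

\begin{remark}\label{rem:parity}
If $dn$ is odd, reveal one more edge at a vertex of $\Gamma$ of degree less than $d$. With probability $1-o(1)$ it leads to a new vertex, and the theorem applies to the enlarged graph. The matrix $H_\Gamma$ is the Schur complement of the enlarged matrix with respect to its new diagonal entry $\zeta^{-1}>0$. So the three cases, as well as $\rho$ and $s$, are unchanged.
\end{remark}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{lem:perm}]
By polarization and $Y\one=0$, we may assume that $u=v\perp\one$ and $\|u\|\le1$. The terms with $i=j$ contribute at most $N^{-1}\sum_x|Y_{xx}|$.

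In the second moment of the sum over $i\ne j$, the two pairs of indices involve two, three or four distinct values. In each case the sum of the products of entries of $u$ is $O(1)$, because $\sum_iu_i=0$. Since $\sum_{y\ne x}Y_{xy}=-Y_{xx}$, the corresponding sums of products of entries of $Y$ are
\[
O(\|Y\|_\HS^2),\qquad O(\|Y\|_\HS^2),\qquad |\Tr Y|^2+O(\|Y\|_\HS^2)=O(N\|Y\|_\HS^2).
\]
They are divided by numbers of order $N^2$, $N^3$ and $N^4$ respectively. So the second moment is $O(N^{-2}\|Y\|_\HS^2)$.
\end{proof}

\subsection{Counting non-backtracking walks}

\begin{proof}[Proof of Lemma \ref{lem:poisson}]
We first prove (i) in the pairing model \cite{Bol}, where the $dN$ half-edges are matched uniformly.

\emph{Exploration.} Explore breadth first from the roots $1,\dots,K$, pairing one at a time all half-edges at vertices of depth at most $h-1$. This takes $O(\sqrt N)$ steps and reveals every walk of length at most $2h$ between roots.

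A step is a \emph{collision} if the partner belongs to a vertex that has already been discovered. The other steps build a forest. A collision between half-edges at depths $l$ and $l'$ in the trees of $i$ and $j$ produces a non-backtracking walk from $i$ to $j$ of length $l+l'+1$. If $i=j$, it produces two such walks, each the reverse of the other.

Each step is a collision with conditional probability $O(N^{-1/2})$, so the expected number of collisions is bounded. The expected number that involve a depth below $h-M$ is $O((Kq^{h-M})^2/N)=O(q^{-2M})$. We fix $M$, discard the event that such a collision occurs, and let $M\to\infty$ at the end.

\emph{Collisions are far apart.} With probability $1-O(N^{-1/2})$, no two distinct half-edges that take part in collisions are within distance $2M$ in the forest. Indeed, only $O(1)$ half-edges are this close to a given one. At each step, the partner is close to the current half-edge with probability $O(1/N)$. After a collision, a given nearby half-edge takes part in a later collision with probability $O(N^{-1/2})$.

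On this event the explored graph is simple. A non-backtracking walk between roots that traverses collision edges at least twice has length greater than $2(h-M)+2M=2h$. So the walks of length at most $2h$ are exactly those produced by single collisions.

\emph{Poisson coupling.} Index the half-edges by their positions in $K$ complete trees, processed in a fixed breadth first order. Call a pair $(a,b)$ \emph{potential} if, in the absence of collisions, $b$ is discovered and unpaired when $a$ is processed. Attach to the potential pairs independent Poisson variables with mean $1/(dN)$.

At the step of $a$, each potential pair whose half-edges are still available is realized with conditional probability $(1+O(N^{-1/2}))/(dN)$. There are $O(\sqrt N)$ potential pairs at this step. We can thus couple the step with its Poisson variables, with failure probability $O(1/N)$ times one plus the number of unavailable pairs.

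A collision at depth at least $h-M$ makes $O(1)$ half-edges unavailable, namely the two involved and their descendants. These belong to $O(\sqrt N)$ potential pairs. Summing over the steps, the coupling fails with probability $O(N^{-1/2})$.

Take two distinct half-edges of depth $l\le h-1$, with $a$ processed before $a'$. They give the potential pair $(a,a')$, of length $2l+1$. They also give $q$ potential pairs of length $2l+2$, formed by $a'$ and a child of $a$. Every potential pair arises once in this way.

Each tree has $dq^l$ half-edges of depth $l$. For $i\ne j$, the total means are therefore $d_{2l+1}/N$ and $d_{2l+2}/N$. For $i=j$ they are half as large, up to errors whose sum over $i$ and $l$ is $O(Kq^h/N)=O(N^{-1/2})$. This proves (i) in the pairing model.

\emph{Simple graphs.} Given the exploration, the remaining half-edges are paired uniformly, and all but $O(\sqrt N)$ vertices still have $d$ of them. This pairing duplicates an explored edge with probability $O(N^{-1/2})$. By the usual factorial moment computation \cite{Bol}, it is simple with probability $e^{-(d^2-1)/4}+o(1)$, uniformly in the outcome of the exploration. Conditioning on simplicity therefore changes the law of the exploration by $o(1)$ in total variation.

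\emph{Proof of (ii).} The chosen edges are disjoint with probability $1-o(1)$. After relabelling, we may then take the roots to be $1,\dots,K$, joined in pairs by prescribed edges. Run the same exploration, counting the prescribed edges as part of the forest.

Each root now has $q$ free half-edges instead of $d$, so all means are multiplied by $(q/d)^2$. The only non-backtracking walks between roots that use no collision are the prescribed edges. A walk that uses one collision can cross a prescribed edge only at its first step, at its last step, or at both. These possibilities give the terms in (ii).
\end{proof}

\end{document}
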